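\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{condition}[thm]{Condition}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\N}{\mathbb N}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ord}{ord}

\title{Seven-manifolds with arbitrarily many $3$-Sasakian structures.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that there is no uniform bound on the number of $3$-Sasakian structures on a closed $7$-manifold.
For every $s$ there is a simply-connected rational homology $7$-sphere with $2^s$ pairwise non-isometric $3$-Sasakian metrics of equal volume.
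The previous record in the literature was two.
The manifolds are links of symplectic singularities attached to lists of lattice vectors.
A mutation of the list changes the singularity, but an $h$-cobordism shows that it does not change the link.
\end{abstract}

\maketitle

\section{Introduction.}

\subsection{Background and results.}
A Riemannian manifold is \emph{$3$-Sasakian} if its metric cone is hyperk\"ahler.
On a closed manifold such structures are infinitesimally rigid \cite{PP}, so it is natural to count them.
Boyer and Galicki \cite{BG} asked whether a manifold can carry more than one.
Hepworth \cite{He} computed the integer cohomology of the toric examples of Boyer, Galicki, Mann, and Rees \cite{BGMR}, with a view to their diffeomorphism classification and to the question of how many $3$-Sasakian structures a single manifold can carry.
The best answer that we know of in the literature came from a computer search.

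\begin{thm*}[Chinburg, Escher, and Ziller \cite{CEZ}]
Among the $3$-Sasakian Eschenburg spaces with $|H^4|\leqslant 10^7$ there is exactly one pair that are diffeomorphic but not isometric.
\end{thm*}

We prove that the number can be arbitrarily large.

\begin{thm}\label{Main_Thm}
For every $s\geqslant 1$ there is a closed, simply-connected $7$-manifold, with the rational homology of $S^7$, that carries $2^s$ pairwise non-isometric $3$-Sasakian metrics, all of the same volume.
\end{thm}

The manifold depends on $s$; we do not address whether one manifold can carry infinitely many structures \cite[Question 8.10]{BG}.
The examples are not toric.
They are the links $M_\lambda$ of graded affine fourfolds $X_\lambda$, defined below for each sequence $\lambda=(\lambda_1,\ldots,\lambda_k)$ of pairs of positive integers $\lambda_p=(a_p,b_p)$ that satisfies the following.

\begin{condition}\label{Condition}\hfill
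\begin{enumerate}
\item The \emph{slopes} $b_p/a_p$ are strictly decreasing, and $k\geqslant 5$.
\item $\gcd(a_p,b_p)=1$ for each $p$.
\item $\sum a_p=\sum b_p$, and this number is odd.
\end{enumerate}
\end{condition}

\begin{thm}\label{Metric_Thm}
Let $\lambda$ and $\lambda'$ satisfy Condition \ref{Condition}.
\begin{enumerate}
\item The vertex of $X_\lambda$ is an isolated symplectic singularity.
Its link $M_\lambda$ is a simply-connected rational homology $7$-sphere, and carries a $3$-Sasakian metric $g_\lambda$ whose volume is determined by the Hilbert series of $X_\lambda$.
\item If $g_\lambda$ and $g_{\lambda'}$ are isometric, or if the two singularities are analytically isomorphic, then the sets of slopes of $\lambda$ and $\lambda'$ are related by a map $t\mapsto\kappa t$ or $t\mapsto\kappa/t$ with $\kappa>0$.
\end{enumerate}
\end{thm}

The \emph{mirror} of a sequence of pairs is obtained by reversing its order and exchanging the entries of each pair.
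The next theorem is the heart of the article.

\begin{thm}\label{Mutation_Thm}
Let $\lambda$ be the concatenation of sequences $\lambda^1,\lambda^2,\lambda^3$, each of length at least two, with sums $(a,b)$, $(\alpha,\alpha)$, $(b,a)$ respectively.
Let $\lambda'$ be obtained by replacing $\lambda^2$ with its mirror.
Suppose that $\lambda$ and $\lambda'$ satisfy Condition \ref{Condition}, and that
\[\gcd\bigl(\alpha,\,2(b-1)\bigr)=1.\]
Then $M_\lambda$ and $M_{\lambda'}$ are diffeomorphic, and $X_\lambda$ and $X_{\lambda'}$ have the same Hilbert series.
\end{thm}

We call $\lambda'$ a \emph{mutation} of $\lambda$, by analogy with Conway's mutation of knots.
An example, with $\alpha=57$ and $b=8$, is
\begin{gather*}
(1,3),(1,2),(2,3),\ \ (13,14),(14,15),(1,1),(29,27),\ \ (5,3),(3,1),\\
(1,3),(1,2),(2,3),\ \ (27,29),(1,1),(15,14),(14,13),\ \ (5,3),(3,1).
\end{gather*}
Theorem \ref{Main_Thm} is proved by nesting $s$ mutations.
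The same examples give:

\begin{cor}\label{Singularity_Cor}
For every $s$ there are $2^s$ pairwise non-isomorphic isolated symplectic singularities of dimension four, with the same Hilbert series, whose links are simply-connected and diffeomorphic.
\end{cor}

The metrics are supplied by a recent preprint of Odaka \cite{Od}, which builds on work of Namikawa and Odaka \cite{NO} and of Xu and Zhuang \cite{XZ}.
We state the result in Section \ref{Metric_Section}.
Theorem \ref{Mutation_Thm} and Corollary \ref{Singularity_Cor} do not depend on it.

\subsection{The construction of the $M_\lambda$.}
We need slightly more general data.
A \emph{list} is a sequence $\lambda$ of pairs of positive integers with strictly decreasing slopes and with $\sum a_p,\sum b_p\geqslant 5$.
A \emph{parameter} is a sequence of real numbers $c_1\geqslant\cdots\geqslant c_k>0$.
Set $R=\C[\phi_1,\phi_2]$ and $z_i=\phi_i^2$, and define
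\[\ell^\pm_p=c_p^{-1}\phi_1\pm c_p\phi_2,\qquad N_p=\ell^+_p\ell^-_p,\qquad F_1=\prod N_p^{a_p},\qquad F_2=\prod N_p^{b_p}.\]
The $N_p$ are linear forms in $z=(z_1,z_2)$.
Let
\[E=\C[z_1,z_2,u_1,u_2,v_1,v_2][N_1^{-1},\ldots,N_k^{-1}]\big/(u_i^2-z_iv_i^2-F_i)_{i=1,2}.\]
The group $W=(\Z/2)^2$, generated by the sign changes $s_i\colon\phi_i\mapsto-\phi_i$, acts on $R\otimes_{\C[z]}E$ with invariants $E$.
The elements $x_i=u_i+\phi_iv_i$ satisfy $x_i\,s_i(x_i)=F_i$.
Each $f\in R\otimes_{\C[z]}E$ is uniquely a finite sum $\sum_{m\in\Z^2}f_mx^m$, where $x^m=x_1^{m_1}x_2^{m_2}$ and $f_m\in\C(\phi_1,\phi_2)$.
Put
\begin{gather*}
n^-_p(m)=\min(a_pm_1,b_pm_2),\qquad n^+_p(m)=\min(0,a_pm_1+b_pm_2),\\
\hat x^m=x^m\prod_p(\ell_p^-)^{-n^-_p(m)}(\ell^+_p)^{-n^+_p(m)},\qquad
\mathcal A=\bigoplus_{m\in\Z^2}R[\phi_1^{-1},\phi_2^{-1}]\,\hat x^m.
\end{gather*}
Then $\mathcal A$ is a ring because the $n^\pm_p$ are superadditive, and $W$ permutes the $\hat x^m$ up to sign.
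We define
\[A(\lambda,c)=E\cap\mathcal A,\qquad X(\lambda,c)=\Spec A(\lambda,c).\]
The ring is graded by $\deg\phi_i=1$, $\deg x_1=\sum a_p$, $\deg x_2=\sum b_p$.
We will see that it is finitely generated by elements of positive degree, so $X(\lambda,c)$ is a cone with compact link $M(\lambda,c)=(X(\lambda,c)-0)/\R_{>0}$.
Finally, $X_\lambda$ and $M_\lambda$ are the spaces obtained by taking $c_p^2=b_p/a_p$.

The variety $X_\lambda$ is modelled on a Coulomb branch for $SO(3)\times SO(3)$, with the vectors $(\pm a_p,\pm b_p)$ in place of the weights of a representation.
Describing such a variety by its behaviour in codimension one, and filtering it as we do, go back to Braverman, Finkelberg, and Nakajima \cite{BFN}; see also \cite{Te,We2}.
Bielawski and Foscolo \cite{BF} proposed the use of general Weyl-invariant collections of weights.
The operators in Proposition \ref{Basis_Prop} imitate those of Webster \cite{We1}, and the resulting Hilbert series is the monopole formula of \cite{CHZ}.
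We prove directly everything that we need about these varieties.

\subsection{Outline of the article.}
Sections \ref{Ring_Section} and \ref{Singular_Section} describe $A(\lambda,c)$ and locate the singular points of $X(\lambda,c)$.
Theorem \ref{Metric_Thm} is proved in Section \ref{Metric_Section}.

The symplectic form exists for a special value of $c$, but the diffeomorphism type of the link does not change while the $c_p$ remain distinct.
This freedom lets us make several $c_p$ coalesce, and Section \ref{Merge_Section} shows that the corresponding vectors can then be replaced by their sum outside a compact subset of the link.
In Section \ref{Cut_Section} we deduce that $M_{\lambda'}$ is obtained from $M_\lambda$ by cutting and regluing along a bundle of lens spaces over a $3$-manifold.

In Section \ref{Cobordism_Section}, which is purely topological, we fill the mapping torus of the regluing map to obtain an $h$-cobordism.
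This works because $s_1s_2$ makes the monodromy of the bundle act by $-1$ on the first homology of the lens space.
Section \ref{Final_Section} completes the proofs.

\section{The ring $A(\lambda,c)$.}\label{Ring_Section}
Fix a list and a parameter, write $A$ and $X$ for the ring and its spectrum, and consider $z\colon X\to\C^2$.
Where all $N_p\neq0$, $X$ is $\Spec E$, which is smooth over $\C^2$.
Where $z_1z_2\neq0$, $X$ is the quotient of $\Spec\mathcal A$ by the free action of $W$.
These two descriptions cover everything except the \emph{central fibre} $z^{-1}(0)$.

A \emph{block} is a maximal set $I$ of indices on which $c_p$ is constant.
It determines a line $N_p=0$.
The preimage of this line in the $\phi$-plane is the pair of lines $\ell_p^\pm=0$, which are exchanged by $s_1$ and preserved by $s_1s_2$.
Write $\ell=\ell^-_p$.
Over a neighbourhood of the punctured line $\ell=0$, $\Spec\mathcal A$ is open in the product of $\C$, with coordinate $\ell_p^+$, and the toric threefold
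\[\Spec\bigoplus_m\C[\ell]\,\ell^{-\sum_{p\in I}n_p^-(m)}x^m.\]
Its cone is the cone over the Minkowski sum $Q_I$ of the segments from $(a_p,0)$ to $(0,b_p)$, $p\in I$.
We read off the following.
\begin{enumerate}
\item[(T1)] The divisors over $\ell=0$ correspond to the vertices $\nu$ of $Q_I$, with $\ord\ell=1$ and $\ord x_i=\nu_i$.
We call the divisors of $(\sum_Ia_p,0)$ and $(0,\sum_Ib_p)$ \emph{outer}, and the others \emph{inner}.
The element $s_1s_2$ exchanges the outer divisors.
Each $v_i=(x_i-s_ix_i)/2\phi_i$ vanishes on all inner divisors and on neither outer divisor.
\item[(T2)] If $I=\{p\}$, the threefold is $\C^\ast\times\{y'y''=\ell^{d_p}\}$, where $d_p=\gcd(a_p,b_p)$.
\item[(T3)] If $|I|\geqslant2$, the threefold has a torus-fixed point.
It is smooth elsewhere provided that $d_p=1$ for all $p\in I$.
\end{enumerate}
The ring $A$ consists of the elements of the normal domain $E$ that have non-negative order along all the divisors in (T1).
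It is therefore normal.

For $m\in\N^2$, let $R_m\subset R$ be the invariants of the stabiliser of $m$ in $W$, and set $y^m=\hat x^m\phi_1^{-m_1}\phi_2^{-m_2}$.
Then
\begin{gather}
y^my^{m'}=y^{m+m'}\prod_p(\ell^-_p)^{n_p^-(m+m')-n^-_p(m)-n^-_p(m')},\label{Product_Equation}\\
\deg y^m=\Delta(m):=\sum_p\max(a_pm_1,b_pm_2)-m_1-m_2\geqslant3\max(m_1,m_2).\label{Delta_Equation}
\end{gather}
Filter $A$ by the largest value of $|m_1|+|m_2|$ with $f_m\neq0$.

\begin{prop}\label{Basis_Prop}
For each $m\in\N^2$ and homogeneous $r\in R_m$ there is a homogeneous $f\in A$ whose $m$-th term is $ry^m$ and whose exponents lie in $[-m_1,m_1]\times[-m_2,m_2]$.
Moreover
\[\gr A=\bigoplus_{m\in\N^2}R_m\,y^m.\]
The ring $A$ is finitely generated and free over $\C[z]$, and it varies in a flat family with $c$.
\end{prop}

\begin{proof}
The ring $E$ is free over $\C[z][N_p^{-1}]$ on the products $e_1e_2$, where $e_i$ is $v_i^{j}$ or $u_iv_i^{j-1}$.
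These factors have top terms $(x_i/2\phi_i)^j$ and $\phi_i(x_i/2\phi_i)^j$.
So if $f\in A$ has filtration $m_1+m_2$, then $\phi_1^{m_1}\phi_2^{m_2}f_m\in R_m[N_p^{-1}]$.
Since $f\in\mathcal A$, it follows that $f_mx^m\in R_my^m$.
By $W$-invariance these terms determine the class of $f$ in $\gr A$.
Hence $\gr A\subset\bigoplus R_my^m$.

We now construct $f$.
If $m_1m_2=0$ we take a $\C[z]$-combination of the $e_i$, so suppose that $m_1,m_2>0$.
We treat the $c_p$ as indeterminates; the result will specialise to every parameter.
The operators $D_i=(1-s_i)/\phi_i$ commute and preserve $R\otimes_{\C[z]}E$.
Start with $rx_1x_2$, let a time $t$ run from $0$ to $1$, and proceed as follows.
\begin{itemize}
\item Whenever $tn^-_p(m)$ is a positive integer, divide by $\ell^-_p$.
\item Whenever $tm_i$ is a positive integer, apply $D_i$ and then, if $t<1$, multiply by $x_i$.
\end{itemize}
At equal times the divisions come first.
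The last two operations are $D_1$ and $D_2$, so the result $f$ lies in $E$.
Just before the $j$-th application of $D_i$ the exponents of $x_i$ lie in $[2-j,j]$.
So $D_i$ divides the part of exponent $j$ by $\phi_i$ and leaves all exponents in $[-j,j]$.
Thus $f$ has the required exponents and $m$-th term.

To see that $f\in\mathcal A$, fix $p$.
For $i,j\in\{0,1\}$ define valuations
\[\nu_{ij}\Bigl(\sum f_{m'}x^{m'}\Bigr)=\min_{m'}\bigl(\ord f_{m'}+ia_pm'_1+jb_pm'_2\bigr),\]
where the order is taken along $\ell^+_p$ if $i=j$, and along $\ell^-_p$ otherwise.
We must show that all $\nu_{ij}(f)\geqslant0$.
Note that $s_1$ exchanges $\nu_{0j}$ with $\nu_{1j}$, and $s_2$ exchanges $\nu_{i0}$ with $\nu_{i1}$.
Throughout the construction we maintain a bound $\nu_{ij}\geqslant i\mu_1+j\mu_2$, starting from $\mu_1=\mu_2=0$ for $r$.
Multiplication by $x_1$ adds $a_p$ to $\mu_1$, and multiplication by $x_2$ adds $b_p$ to $\mu_2$.
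Division by $\ell^-_p$ subtracts $1$ from both.
If $\mu_i\geqslant0$, then $D_i$ resets $\mu_i$ to $0$ and leaves the other unchanged.
Between a multiplication by $x_1$ and the next $D_1$ there are at most $a_p$ divisions by $\ell_p^-$, because $n^-_p(m)\leqslant a_pm_1$.
So $\mu_1\geqslant0$ whenever $D_1$ is applied, and likewise for $D_2$.
We therefore finish with $\mu_1=\mu_2=0$.

This computes $\gr A$.
Let $\epsilon_p$ be the primitive vector on the ray through $(b_p,a_p)$.
The rays through $(1,0),\epsilon_1,\ldots,\epsilon_k,(0,1)$ divide the quadrant into cones, and $y^my^{m'}=y^{m+m'}$ on each cone.
So $\gr A$, and hence $A$, is finitely generated.
Each $R_m$ is free over $\C[z]$, so $A$ is free.
All of this holds with the $c_p$ as indeterminates, and the resulting basis specialises to a basis for every parameter.
\end{proof}

In particular the central fibre has codimension two, $A_1=0$, and $A_2$ is spanned by $z_1,z_2$.
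The Hilbert series of $A$ is
\begin{equation}\label{Hilbert_Equation}
\sum_{m\in\N^2}t^{\Delta(m)}\,\mathrm{Hilb}(R_m;t).
\end{equation}

\section{The singular points of $X(\lambda,c)$.}\label{Singular_Section}
The Rees algebra of the filtration defines a flat family of cones $X_\varepsilon$, $\varepsilon\in\C$, with $X_\varepsilon\cong X$ for $\varepsilon\neq0$ and $X_0=\Spec\gr A$.
A closed subcone of $X$ \emph{specialises} to a closed subcone of $X_0$.
Since the projectivised family is proper, the dimension does not drop.

\begin{lemma}\label{Special_Lemma}\hfill
\begin{enumerate}
\item At each nonzero point of the central fibre of $X_0$, one of $y^{(1,0)}$, $y^{(0,1)}$, $y^{\epsilon_1},\ldots,y^{\epsilon_k}$ is nonzero.
The locus in this fibre where all but $y^{\epsilon_p}$ vanish is a line $\Lambda_p$.
\item The open set $y^{\epsilon_p}\neq0$ in $X_0$ is $\C\times\C^\ast\times\{y'y''=(\ell_p^-)^{d_p}\}$.
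\end{enumerate}
\end{lemma}
\begin{proof}
If $r(0)=0$, then $ry^m$ is nilpotent modulo $(z_1,z_2)$.
By \eqref{Product_Equation}, so is $y^my^{m'}$ unless $m$ and $m'$ lie in a common cone.
The reduced central fibre is thus the union of the toric surfaces whose monoids are given by the cones, which proves (1).
After inverting $y^{\epsilon_p}$ the ring contains $R$, and the functions $n^-_q$ with $q\neq p$ are linear near the ray of $\epsilon_p$.
So (2) follows from \eqref{Product_Equation}, just as for (T2).
\end{proof}

\begin{prop}\label{Smooth_Prop}
Suppose that all $d_p=1$.
Then $X$ is smooth at every nonzero point of the central fibre.
Its other nonzero singular points lie on the curves of fixed points in \textup{(T3)}.
If the $c_p$ are distinct, then $M(\lambda,c)$ is a closed smooth $7$-manifold whose diffeomorphism type is independent of $c$.
\end{prop}

\begin{proof}
The set of singular points with $z=0$ and $v_1=v_2=0$ specialises to a set of singular points of $X_0$ with $z=0$ and $y^{(1,0)}=y^{(0,1)}=0$.
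By Lemma \ref{Special_Lemma} it contains no nonzero point.
By symmetry it remains to treat the points with $z=0$ and $v_1\neq0$.

Put $\rho_p=1+c_p^{-2}F_1/(N_pv_1^2)$, which equals $1$ on the central fibre.
Let $\tilde X$ be the variety with coordinates $z_1,z_2,v_1,\psi,\tilde u,\tilde v$ defined by $v_1\prod\rho_p\neq0$ and
\[\psi^2-z_1=F_1/v_1^2,\qquad\tilde u^2-z_2\tilde v^2=\prod\rho_p^{-b_p}.\]
It is smooth by the Jacobian criterion, since $dF_1$ vanishes at $z=0$, and its fibres over $\C^2$ are surfaces.
We have
\[(c_p^{-1}\psi-c_p\phi_2)(c_p^{-1}\psi+c_p\phi_2)=N_p\rho_p.\]
So the formulas
\[u_1=\psi v_1,\qquad x_2=(\tilde u+\phi_2\tilde v)\prod(c_p^{-1}\psi-c_p\phi_2)^{b_p}\]
identify $\tilde X$ with the open set $v_1\prod\rho_p\neq0$ of $X$, away from the lines $N_p=0$.

Over the line $\ell=0$ of a block $I$, the pullback of $\tilde X$ to the $\phi$-plane has two divisors $\psi=\pm\phi_1$, exchanged by $s_1s_2$.
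Along $\psi=\phi_1$ we have $\ord\ell=1$, $\ord x_1=0$ and $\ord x_2=\sum_Ib_p$.
The functions $x_1$ and $x_2\ell^{-\sum_I b_p}$ restrict to coordinates on the fibres of this divisor.
So these two divisors are the outer ones, which by (T1) are exactly those of $X$ that meet $v_1\neq0$.
Thus $\tilde X$ and our open subset of $X$ are normal affine varieties with the same function field and the same prime divisors.
They are therefore equal, and $X$ is smooth there.

The second claim follows from (T2) and (T3).
The third follows from Ehresmann's theorem, since the strictly decreasing parameters form a convex set.
\end{proof}

\section{Proof of Theorem \ref{Metric_Thm}.}\label{Metric_Section}
In this section $\lambda$ satisfies Condition \ref{Condition} and $X=X_\lambda$.
Thus $\ell^\pm_p$ is proportional to $a_p\phi_1\pm b_p\phi_2$.

\begin{lemma}\label{Symplectic_Lemma}
$X$ has symplectic singularities, with a symplectic form of degree $1$.
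\end{lemma}
\begin{proof}
Let $\vartheta_i=d\log x_i-\frac12d\log F_i$ and $\omega=d\phi_1\wedge\vartheta_1+d\phi_2\wedge\vartheta_2$.
This form is closed, $W$-invariant and of degree $1$.
It is regular and nondegenerate where $z_1z_2\prod N_p\neq0$.

Along a divisor $\nu$ over $\ell=\ell_p^-=0$, write $x_i=\ell^{\nu_i}w_i$.
Then $\phi_1,\phi_2,w_1,w_2$ are coordinates at a general point.
The possible pole of $\omega$ is
\[\bigl((\nu_1-\tfrac12a_p)d\phi_1+(\nu_2-\tfrac12b_p)d\phi_2\bigr)\wedge d\log\ell=\pm\tfrac12(a_pd\phi_1-b_pd\phi_2)\wedge d\log\ell=0.\]
So $\omega$ is regular there, and $\omega^2=2\,d\phi_1\wedge d\log w_1\wedge d\phi_2\wedge d\log w_2$ is nonzero.

At a general point over $z_1=0$ we have $\vartheta_1=d(\phi_1h)$, where $h=\phi_1^{-1}\operatorname{artanh}(\phi_1v_1/u_1)$.
The functions $z_1,h,\phi_2,x_2$ are coordinates, and $d\phi_1\wedge\vartheta_1=\frac12dz_1\wedge dh$.
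So $\omega$ is regular and nondegenerate there also, and likewise over $z_2=0$.

Thus $\omega$ is symplectic in codimension one, and hence on all of $X-0$.
The singular set has codimension four, so $\omega$ extends to a resolution by Flenner's theorem \cite{Fl}; see \cite{Be}.
\end{proof}

\begin{lemma}\label{Connected_Lemma}
$M_\lambda$ is simply-connected.
\end{lemma}
\begin{proof}
The general fibre of $z\colon X-0\to\C^2$ is $(\C^\ast)^2$, with coordinates $x_1,x_2$, and each fibre over $\C^2-0$ has a smooth point.
By Nori's lemma \cite[Lemma 1.5]{No}, $\pi_1(X-0)$ is generated by the loops in $x_1$ and $x_2$.

Over a small disc transverse to $z_1=0$ we may take a square root of $F_1$.
So the loop in $x_1$ lies in a copy of the part $|z_1|<\delta$ of the surface $u^2-z_1v^2=1$.
The open set $v\neq0$ of this surface is $\C\times\C^\ast$, and its fundamental group is killed by the line $u=1$, $z_1=0$.
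The surface is therefore simply-connected.
The scaling $(z_1,v)\mapsto(t^2z_1,v/t)$ moves any null-homotopy into $|z_1|<\delta$.
The same argument applies to $x_2$.
\end{proof}

We use the following theorem of Hauser and M\"uller \cite{HM}: the group of analytic automorphisms of an algebraic singularity has a reductive subgroup that contains a conjugate of every reductive algebraic subgroup.
In particular, any torus is conjugate into any maximal torus.

\begin{lemma}\label{Torus_Lemma}
The grading defines a maximal torus $\C^\ast$ of the automorphism group of the germ $(X,0)$.
If the germs of $X_\lambda$ and $X_{\lambda'}$ are isomorphic, then the slopes are related as in Theorem \ref{Metric_Thm}(2).
\end{lemma}
\begin{proof}
The map $z$ is determined by $A_2$, up to a linear change of coordinates.
Its nonzero critical values form the $k$ lines $z_1/z_2=(b_p/a_p)^2$.
Its nonzero regular values with disconnected fibre form the two axes.

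A torus $T$ containing $\C^\ast$ acts on the graded ring $A$.
It preserves the $k$ lines, so it acts on $A_2$ by scalars.
A one-parameter subgroup acting trivially on $A_2$ acts on the general fibre $(\C^\ast)^2$ by translations.
These are given by an element of $\pi_1((\C^\ast)^2)$ that is invariant under monodromy.
The monodromy includes $s_1s_2=-1$, so this element is zero.
Hence $T=\C^\ast$.

Isomorphic germs therefore have isomorphic graded rings.
Such an isomorphism induces a linear map of $\C^2$ that matches the axes and the critical lines, and this gives the second claim.
\end{proof}

\begin{thm*}[{Odaka \cite[Corollary 1.3]{Od}}]
Every symplectic singularity has the same analytic germ as the vertex of an affine variety $C$ with a good torus action, whose smooth locus carries a hyperk\"ahler cone metric.
The metric is K\"ahler for the given complex structure, and its Reeb field lies in the torus.
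\end{thm*}

\begin{proof}[Proof of Theorem \ref{Metric_Thm}]
Apply Odaka's theorem to $X$.
By Lemma \ref{Torus_Lemma} the torus of $C$ is conjugate to our $\C^\ast$, so $C\cong X$ as graded varieties.
This gives a $3$-Sasakian metric $g_\lambda$ on $M_\lambda$.
The Reeb field acts on the volume form $\omega^2$ with weight $4$, so it defines twice our grading.
By \cite{MSY} the volume of $g_\lambda$ is a universal multiple of $\lim_{t\to1}(1-t)^4\,\mathrm{Hilb}(A;t)$.

We have $b_1(M_\lambda)=b_3(M_\lambda)=0$ by \cite{GS}.
The quotient $(X-0)/\C^\ast$ is a Fano orbifold, so its second rational cohomology is spanned by divisors, and this group surjects onto $H^2(M_\lambda;\Q)$.
To prove $b_2=0$ it is therefore enough to show that the class group of $X$ is torsion.
The preimage in $X$ of every irreducible curve in $\C^2$ is reduced and irreducible.
For the lines $N_p=0$ this follows from (T1).
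For the axis $z_1=0$ it holds because $u_1^2$ is there a nonzero multiple of an odd power of $z_2$, and similarly for the other axis.
So all prime divisors that do not dominate $\C^2$ are principal.
The class group of $X$ thus equals that of the generic fibre, which is torsion because this fibre becomes a split torus over $\C(\phi_1,\phi_2)$.
With Lemmas \ref{Symplectic_Lemma} and \ref{Connected_Lemma}, this proves (1).

The cone is not flat, since otherwise $X\cong\C^4$, contrary to Lemma \ref{Torus_Lemma}.
So it is irreducible by Gallot's theorem \cite{Ga}, and its holonomy is $Sp(2)$ by Berger's classification.
Its parallel orthogonal complex structures then form a $2$-sphere, on which the isometric $Sp(1)$-action is transitive.
An isometry $M_\lambda\to M_{\lambda'}$ can thus be modified to give a biholomorphism of the punctured cones.
This extends over the vertices by normality, and (2) follows from Lemma \ref{Torus_Lemma}.
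\end{proof}

\section{Merging a block.}\label{Merge_Section}
Let $\lambda$ be any list, $c$ any parameter, and $I$ a block with $|I|\geqslant2$.
We \emph{merge} $I$ by replacing its vectors with their sum $(a_\ast,b_\ast)$, keeping the same value of $c$.
Objects attached to the new list carry an asterisk.
The $F_i$ and $E$ are unchanged, and $A_\ast$ is defined by dropping the conditions along the inner divisors of $I$.
The inclusion $A\subset A_\ast$ gives a birational morphism $\pi\colon X_\ast\to X$.

Let $\Sigma\subset X$ be the closure of the union of the inner divisors of $I$.
Let $S\subset X_\ast$ be the closure of the surface $y'=y''=0$ of (T2), along which the two outer divisors meet.

\begin{lemma}\label{Merge_Lemma}\hfill
\begin{enumerate}
\item $\pi$ restricts to an isomorphism $X_\ast-S\to X-\Sigma$, and $S$ is the set of points at which $\pi$ is not quasi-finite.
\item $S\cap z^{-1}(0)$ specialises to the line $\Lambda_\ast$ of the merged vector.
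\item If $d=\gcd(a_\ast,b_\ast)\geqslant2$, then near each point of $S-0$ the variety $X_\ast$ is analytically isomorphic to $\C^2\times\{y'y''=w^d\}$, with $S$ as its singular set.
\end{enumerate}
\end{lemma}

\begin{proof}
Central fibres have codimension two, so $A_\ast$ is the ring of regular functions on $X-\Sigma$.
Hence $A[f^{-1}]=A_\ast[f^{-1}]$ for every $f\in A$ that vanishes on $\Sigma$, and $\pi$ is an isomorphism over $X-\Sigma$.
Let $S'=\pi^{-1}(\Sigma)$.
Over the punctured line of $I$, both $X-\Sigma$ and $X_\ast-S$ consist of the open torus orbits in the outer divisors.
So $S\subset S'\subset S\cup z^{-1}(0)$, and $S'$ has codimension two.
If $\pi$ were quasi-finite at a point of $S'$, then it would be a local isomorphism there by Zariski's main theorem, and $S'$ would contain a divisor.
Thus $S'$ is the non-quasi-finite locus of $\pi$.

The map $\pi$ extends to the Rees families, where its non-quasi-finite locus is closed.
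At $\varepsilon=0$ it is given by $y^m\mapsto\ell^{j(m)}y^m_\ast$, where $j(m)=0$ unless $m$ is interior to the cone spanned by the $\epsilon_p$, $p\in I$.
It therefore becomes an isomorphism on inverting $y^{(1,0)}$, $y^{(0,1)}$, or $y^{\epsilon_q}$ with $q\notin I$.
By Lemma \ref{Special_Lemma}, $S'\cap z^{-1}(0)$ specialises into $\Lambda_\ast$, and so has dimension at most one.
The cone $S\cap z^{-1}(0)$ is cut out in $S$ by one equation, so it is nonzero, and (2) follows.

We now know that $S'$ is the union of $S$ and finitely many $\C^\ast$-orbits.
The set $\Sigma-0$ is connected, because each of its components contains the curve of fixed points in (T3).
Since $X$ is normal, removing $\Sigma$ does not disconnect a connected neighbourhood of $\Sigma-0$.
So $(X-\Sigma)/\R_{>0}$ has one end.
The same is then true of $(X_\ast-S')/\R_{>0}$, so $S'-0$ is connected.
An orbit not contained in $S$ would be a separate component of $S'-0$.
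Hence $S'=S$, which proves (1).

Away from the central fibre, (3) is (T2).
By Lemma \ref{Special_Lemma}(2) and the semiuniversal deformation of the $A_{d-1}$ singularity, near a nonzero point of $\Lambda_\ast$ the Rees family has the form
\[y'y''=w^d+\sum_{j\leqslant d-2}h_j(\zeta,\varepsilon)w^j,\qquad\zeta\in\C^2.\]
Fix a small $\varepsilon\neq0$.
By (2), every nonzero point of $S\cap z^{-1}(0)$ can be scaled into this chart.
Near such a point, $S$ has a dense open set of singularities of type $\C^2\times A_{d-1}$.
At each of these the right-hand side has multiplicity $d$, so it has a $d$-fold root in $w$, and all $h_j$ vanish.
The corresponding $\zeta$ fill an open set, so $h_j(\,\cdot\,,\varepsilon)=0$ identically.
This proves (3).
\end{proof}

\section{Mutation of the link.}\label{Cut_Section}
Let $\lambda$ and $\lambda'$ be as in Theorem \ref{Mutation_Thm}.
Note that $b>a$, and that $\alpha\geqslant3$ is odd.
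Fix $\gamma>1$, and let $c^0$ be the parameter equal to $\gamma,1,\gamma^{-1}$ on $\lambda^1,\lambda^2,\lambda^3$ respectively.
Merging all three blocks, in either $\lambda$ or $\lambda'$, gives the same variety $X_{\ast\ast}$, with list $(a,b),(\alpha,\alpha),(b,a)$ and link $M_{\ast\ast}$.
It contains three surfaces $S_1,S_2,S_3$ with links $K_1,K_2,K_3$.
The surfaces can meet only in the central fibre, so the $K_j$ are disjoint by Lemma \ref{Merge_Lemma}(2).
Write $S=S_2$ and $K=K_2$.

For any list with $\sum a_p=\sum b_p$ odd, the substitution
\[\sigma\colon\quad\phi_1\leftrightarrow\phi_2,\qquad x_1\mapsto ix_2,\qquad x_2\mapsto ix_1\]
gives an isomorphism with the variety of the mirror list, with $c$ reversed and inverted.
Indeed it sends each $\ell^\pm_p$ to $\pm$ the corresponding form, and so sends $F_1,F_2$ to $-F_2,-F_1$.
In particular $\sigma$ is an automorphism of $X_{\ast\ast}$ of finite order.

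Let $L=S^3/(\Z/\alpha)$ be the link of $\C^2/(\Z/\alpha)=\{xy=w^\alpha\}$.
The normaliser of $\Z/\alpha$ in $U(2)$, modulo $\Z/\alpha$, is a group $G$ acting on $L$.
Its identity component $G^\circ$ consists of the maps
\[(x,y,w)\mapsto(t_1x,t_2y,t_3w),\qquad|t_j|=1,\quad t_1t_2=t_3^\alpha.\]
Its other component contains the involution $\iota$ that exchanges $x$ and $y$.

By Lemma \ref{Merge_Lemma}(3), $K$ is a closed $3$-manifold, and near $K$ the space $M_{\ast\ast}$ is an orbifold with transverse model $\C^2/(\Z/\alpha)$.
Let $Y$ be the boundary of a small tubular neighbourhood of $K$, formed using $\sigma$-invariant metrics.
Then $Y\to K$ is a bundle with fibre $L$ and structure group $G$.

\begin{lemma}\label{K_Lemma}
$K$ is connected, and $\pi_1(K)$ is finite of order prime to $\alpha$.
The monodromy $\pi_1(K)\to G/G^\circ$ is nontrivial.
The map $\sigma$ fixes $K$, and acts on $Y$ by a gauge transformation $\varphi$ with values in $G-G^\circ$.
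\end{lemma}

\begin{proof}
Here $\ell=\phi_1-\phi_2$.
Near $\ell=0$, $\Spec\mathcal A$ is given by $x_1x_2=\ell^\alpha\eta$ with $\eta$ invertible.
The preimage of $S$ is $x_1=x_2=\ell=0$.
This is a torus $(\C^\ast)^2$ with coordinates $\tau=\phi_1$ and $t=\eta/\tau^{\deg\eta}$.
The surface $S-z^{-1}(0)$ is its quotient by $s_1s_2$, which sends $\tau$ to $-\tau$ and $t$ to a multiple of $t^{-1}$.
Since $s_1s_2$ exchanges the two branches $x_1=\ell=0$ and $x_2=\ell=0$, the monodromy is nontrivial.
The map $\sigma$ also exchanges these branches.
It fixes $\tau$, and it multiplies $\eta$ by $i^2(-1)^\alpha=1$.
This proves the statement about $\sigma$.

Let $\delta=\Delta(1,1)=\alpha+2(b-1)$, computed for the merged list.
Its function $\Delta$ is convex, homogeneous and symmetric, so $\Delta(m)\geqslant\delta\min(m_1,m_2)$.
Only diagonal exponents survive on restriction to our torus.
So an element $f$ of Proposition \ref{Basis_Prop} restricts to a combination of monomials $\tau^et^j$ with $e\geqslant\Delta(m)$ and $|j|\leqslant\min(m_1,m_2)$, and hence with $e\geqslant\delta|j|$.
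We obtain a graded morphism
\[\tilde S=\Spec\C[\tau,\tau^\delta t,\tau^\delta t^{-1}]\to S.\]
For $m=(1,1)$ and $r=1$, the restriction of $f$ involves $\tau^\delta t$, and by invariance also $\tau^\delta t^{-1}$.
So $f$ and $z_1$ have no common zero on $\tilde S-0$, and the morphism is finite.

The involution $s_1s_2$ acts freely on $\tilde S-0$, because it exchanges the two lines in $\tau=0$.
The quotient maps finitely and birationally, hence isomorphically, to the smooth surface $S-0$.
Now $\tilde S$ is the $A_{2\delta-1}$ singularity, so $|\pi_1(K)|=4\delta$.
This is prime to $\alpha$ by hypothesis.
\end{proof}

\begin{prop}\label{Cut_Prop}
There are compact smooth manifolds $U$ and $V$ with boundary $Y$ such that $M_\lambda\cong U\cup_{\mathrm{id}}V$ and $M_{\lambda'}\cong U\cup_\varphi V$.
\end{prop}

\begin{proof}
Write a parameter as $(c',c'')$, where $c'$ belongs to $\lambda^2$ and $c''$ to $\lambda^1$ and $\lambda^3$, and write $c^0=(c'_0,c''_0)$.
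We consider three families of links:
\begin{itemize}
\item $M(c',c'')$, the link for $\lambda$;
\item $M(c',\ast)$, in which $\lambda^1$ and $\lambda^3$ are merged, with parameters $\gamma^{\pm1}$;
\item $M(\ast,c'')$, in which $\lambda^2$ is merged, with parameter $1$.
\end{itemize}
Apply Lemma \ref{Merge_Lemma}(1) to one block at a time.
It shows that at $c^0$ each of these spaces is obtained from $M_{\ast\ast}$ by replacing some of the $K_j$ with other compact sets, leaving their complement unchanged.
So $Y$ is a separating hypersurface in the smooth part of each.
We call the side containing $K$, or its replacement, the \emph{inside}.
Each family is a submersion along $Y$.
Hence $Y$ extends to a trivial family of separating hypersurfaces for parameters near $c^0$, uniquely up to isotopy.

Fix $(c',c'')$ near $c^0$ with distinct entries, so that $M(c',c'')\cong M_\lambda$ by Proposition \ref{Smooth_Prop}.
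Let $V$ be the inside of $M(c',\ast)$, and let $U$ be the outside of $M(\ast,c'')$.
The non-quasi-finite locus of the merging maps is closed in the family, so it misses $V$.
Lemma \ref{Merge_Lemma}(1) therefore identifies $V$ with the inside of $M(c',c''_0)$.

By Proposition \ref{Smooth_Prop}, the only singular points inside $M(c^0)$ lie on a circle over the punctured line $z_1=z_2$.
Any singular point inside a nearby link is close to this circle, and there are none if the entries of $c'$ are distinct.
So the insides remain smooth as the second parameter moves from $c''_0$ to $c''$.
By Ehresmann's theorem, $V$ is diffeomorphic to the inside of $M(c',c'')$.
Exchanging the roles of $c'$ and $c''$ shows that $U$ is diffeomorphic to its outside.
The identifications of the boundaries with $Y$ all come from trivialising one family of hypersurfaces over a convex set of parameters, so they agree up to isotopy.
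Thus $M_\lambda\cong U\cup_{\mathrm{id}}V$.

In the same way $M_{\lambda'}\cong U\cup_{\mathrm{id}}V'$.
The manifold $U$ is the same, because the family $M(\ast,c'')$ is the same for $\lambda$ and $\lambda'$.
Finally, $\sigma$ maps the family $M(c',\ast)$ for $\lambda$ to the corresponding family for $\lambda'$, compatibly with its action on $M_{\ast\ast}$.
It gives a diffeomorphism $V\to V'$ whose restriction to $Y$ is isotopic to $\varphi$.
\end{proof}

\section{The $h$-cobordism.}\label{Cobordism_Section}
We keep the notation $L$, $G$, $\iota$, with $\alpha\geqslant3$ odd.

\begin{prop}\label{Cobordism_Prop}
Let $Y\to K$ be a bundle with fibre $L$ and group $G$ over a closed connected $3$-manifold.
Suppose that $\pi_1(K)$ is finite of order prime to $\alpha$, and that $\pi_1(K)\to G/G^\circ$ is nontrivial.
Let $\varphi$ be a gauge transformation with values in $G-G^\circ$.
If $M=U\cup_{\mathrm{id}}V$ and $M'=U\cup_\varphi V$ are closed simply-connected $7$-manifolds glued along $Y$, then they are diffeomorphic.
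\end{prop}

The group $G$ contains the central circle $Z$ of maps $(x,y,w)\mapsto(\mu^\alpha x,\mu^\alpha y,\mu^2w)$.
Since $\alpha$ is odd, the centraliser of $\iota$ is $H=Z\times\langle\iota\rangle$.
We first fill the mapping torus of $\iota$.
The construction is suggested by Zeeman's twist-spun knots \cite{Ze}.

\begin{lemma}\label{Filling_Lemma}
The mapping torus $T$ of $\iota\colon L\to L$ bounds, $H$-equivariantly, a compact smooth $5$-manifold $P_0\simeq S^3$.
The only nonzero group $H_j(P_0,L)$ is $H_2(P_0,L)\cong\Z/\alpha$, on which $\iota$ acts by $-1$.
\end{lemma}

\begin{proof}
Put $\xi=(x-y)/2$, $q=((x+y)/2,w)$ and $f(q)=q_1^2-q_2^\alpha$.
Then
\[L=\{(q,\xi)\in S^3\times\C\mid\xi^2=f(q)\},\qquad T=\{(q,\xi,\eta)\in S^3\times\C\times S^1\mid\xi^2=\eta f(q)\}.\]
Here $\iota$ negates $\xi$, the circle $Z$ acts linearly on $q$ and $\xi$, and $H$ fixes $\eta$.
The zero set $\kappa$ of $f$ in $S^3$ is a torus knot, and $0$ is a regular value of $f|_{S^3}$.
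It follows that
\[P_1=\bigl\{(q,\xi,\eta)\in S^3\times\C^2\bigm|\xi^2\bar\eta=f(q),\ -1\leqslant|\eta|^2-|\xi|^2\leqslant1\bigr\}\]
is a compact smooth $H$-manifold.

Consider the levels of $|\eta|^2-|\xi|^2$.
Each positive level is identified with $T$ by $(q,\xi,\eta)\mapsto(q,|\eta|^{1/2}\xi,\eta/|\eta|)$.
Each negative level is identified with $S^3\times S^1$ by $(q,\xi,\eta)\mapsto(q,\xi/|\xi|)$.
The zero level is $S^3\times S^1$ with each circle over a point of $\kappa$ collapsed, and $P_1$ is a double mapping cylinder that retracts onto it.

Let $P_0$ be obtained by gluing $D^4\times S^1$ to the level $-1$.
The action of $H$ extends linearly, and $\partial P_0=T$.
Up to homotopy, $P_0$ is $D^4\times S^1$ with the circles over $\kappa$ collapsed.
This is the homotopy pushout of $S^1\leftarrow\kappa\times S^1\to\kappa$, which is the join $S^1\ast\kappa=S^3$.

The map $H_3(L)\to H_3(T)$ is an isomorphism by the Wang sequence, since $\iota$ preserves orientation and $H_2(L)=0$.
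The map $H_3(T)\to H_3(P_0)$ is an isomorphism because $H_j(P_0,T)\cong H^{5-j}(P_0)=0$ for $j=3,4$.
So the only nonzero relative group is $H_2(P_0,L)\cong H_1(L)=\Z/\alpha$, and $\iota$ acts on this by $-1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Cobordism_Prop}]
The action on $w$ defines a character $\chi\colon G\to S^1$.
The function $\chi(\varphi)\colon K\to S^1$ is null-homotopic, since $\pi_1(K)$ is finite.
Multiplying $\varphi$ by a null-homotopic map $K\to Z$, we may isotope it so that $\chi(\varphi)=1$.
Every element of $G-G^\circ$ with $\chi=1$ is conjugate to $\iota$.
So $\varphi$ reduces the structure group to $H$, and acts as $\iota$ in each fibre.

Let $P\to K$ be the associated bundle with fibre $P_0$.
It is a compact $8$-manifold whose boundary is the mapping torus of $\varphi$.
By Lemma \ref{Filling_Lemma} and the Serre spectral sequence,
\[H_j(P,Y)\cong H_{j-2}(K;\underline{\Z/\alpha}),\]
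where the coefficients are twisted by the nontrivial sign character of $\pi_1(K)$.
Since $|\pi_1(K)|$ is prime to $\alpha$, these groups are the coinvariants of the twisted action on the mod $\alpha$ homology of the universal cover.
That cover is a homotopy $3$-sphere, and the deck group acts trivially on its homology.
As $\alpha$ is odd, the coinvariants vanish.
Thus $Y\to P$ is a homology equivalence.
It is also surjective on fundamental groups, because $L$ is connected and $P_0$ is simply-connected.

Glue $U\times[0,1]$ and $V\times[0,1]$ to $P$ along two disjoint copies of $Y\times[0,1]$ in the mapping torus $\partial P$, and smooth the corners.
The result is a cobordism $\mathcal W$ from $M$ to $M'$.
By excision $H_\ast(\mathcal W,M)\cong H_\ast(P,Y)=0$, and likewise for $M'$.
By van Kampen's theorem $\pi_1(M)\to\pi_1(\mathcal W)$ is onto, so $\mathcal W$ is simply-connected.
Hence $\mathcal W$ is an $h$-cobordism, and $M\cong M'$ by Smale's theorem \cite{Sm}.
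\end{proof}

\section{Proofs of Theorems \ref{Mutation_Thm} and \ref{Main_Thm}.}\label{Final_Section}

\begin{proof}[Proof of Theorem \ref{Mutation_Thm}]
The manifolds are simply-connected by Lemma \ref{Connected_Lemma}.
They are therefore diffeomorphic by Lemma \ref{K_Lemma} and Propositions \ref{Cut_Prop} and \ref{Cobordism_Prop}.

Let $\mu$ be the largest slope in $\lambda^2$ or its mirror, and consider the cone $\mu^{-1}\leqslant m_1/m_2\leqslant\mu$.
On this cone, $\lambda^1$ and $\lambda^3$ contribute $b(m_1+m_2)$ to the sum in \eqref{Delta_Equation}, so $\Delta_{\lambda'}(m_1,m_2)=\Delta_\lambda(m_2,m_1)$.
Outside it, $\lambda^2$ and its mirror both contribute $\alpha\max(m_1,m_2)$, so $\Delta_{\lambda'}=\Delta_\lambda$.
The series \eqref{Hilbert_Equation} therefore agree.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main_Thm} and Corollary \ref{Singularity_Cor}]
Set $h_1=2$, and for $2\leqslant j\leqslant s+1$ define
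\[\beta_j=3+\sum_{i<j}(2h_i+1),\qquad h_j=(\beta_j-1)h_{j-1}.\]
For $\theta\in\{\pm\}^{s+1}$, let $\lambda(\theta)$ consist of $(1,3)$, $(1,1)$, $(3,1)$ and three further vectors at each level $j=1,\ldots,s+1$, all arranged by decreasing slope.
The vectors at level $j$ are
\[(h_j-1,h_j),\qquad(h_j,h_j+1),\qquad(2h_j+1,2h_j-1)\]
if $\theta_j=+$, and their mirror images if $\theta_j=-$.

In either case, the vectors at level $j$ of slope greater than $1$ have sum $(2h_j-1,2h_j+1)$.
Their slopes lie in $[1+1/h_j,\,1+1/(h_j-1)]$, and these intervals are disjoint and lie below $3$.
The mirror statements hold for the vectors of slope less than $1$.
All the vectors are primitive, and $\sum a_p=\sum b_p=5+4\sum h_j$.
So $\lambda(\theta)$ satisfies Condition \ref{Condition}.

Fix $j\geqslant2$, and let $\lambda^2$ consist of $(1,1)$ and the levels $i\geqslant j$.
Then $\alpha=1+4\sum_{i\geqslant j}h_i$ and $b=\beta_j$.
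Since $\beta_j-1$ divides $h_i$ for all $i\geqslant j$, we have $\alpha\equiv1$ modulo $2(b-1)$.
So Theorem \ref{Mutation_Thm} applies, and the mutation changes the signs $\theta_i$ for $i\geqslant j$.
These mutations act transitively on the $2^s$ sequences with $\theta_1=+$.
The corresponding manifolds $M_{\lambda(\theta)}$ are therefore all diffeomorphic, and the Hilbert series all agree.
By Theorem \ref{Metric_Thm}(1), the metrics have the same volume.

Suppose that two of these sequences give isometric metrics or isomorphic singularities.
Both sets of slopes have maximum $3$ and minimum $1/3$, so $\kappa=1$ in Theorem \ref{Metric_Thm}(2).
The two lists are then equal or mirror to each other.
The mirror of $\lambda(\theta)$ is $\lambda(-\theta)$, which is excluded since $\theta_1=+$ for both.
So the sequences are equal.
This completes the proof.
\end{proof}

\begin{thebibliography}{99}
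\bibitem{Be} A. Beauville, \emph{Symplectic singularities}, Invent. Math. 139 (2000).
\bibitem{BF} R. Bielawski and L. Foscolo, \emph{Hypertoric varieties, $W$-Hilbert schemes, and Coulomb branches}, arXiv:2304.08125.
\bibitem{BG} C. P. Boyer and K. Galicki, \emph{3-Sasakian manifolds}, Surv. Differ. Geom. VI (1999); arXiv:hep-th/9810250.
\bibitem{BGMR} C. P. Boyer, K. Galicki, B. M. Mann, and E. G. Rees, \emph{Compact 3-Sasakian 7-manifolds with arbitrary second Betti number}, Invent. Math. 131 (1998).
\bibitem{BFN} A. Braverman, M. Finkelberg, and H. Nakajima, \emph{Towards a mathematical definition of Coulomb branches of 3-dimensional $\mathcal N=4$ gauge theories, II}, Adv. Theor. Math. Phys. 22 (2018).
\bibitem{CEZ} T. Chinburg, C. Escher, and W. Ziller, \emph{Topological properties of Eschenburg spaces and 3-Sasakian manifolds}, Math. Ann. 339 (2007).
\bibitem{CHZ} S. Cremonesi, A. Hanany, and A. Zaffaroni, \emph{Monopole operators and Hilbert series of Coulomb branches of 3d $\mathcal N=4$ gauge theories}, JHEP 01 (2014), 005.
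\bibitem{Fl} H. Flenner, \emph{Extendability of differential forms on non-isolated singularities}, Invent. Math. 94 (1988).
\bibitem{GS} K. Galicki and S. Salamon, \emph{Betti numbers of 3-Sasakian manifolds}, Geom. Dedicata 63 (1996).
\bibitem{Ga} S. Gallot, \emph{\'Equations diff\'erentielles caract\'eristiques de la sph\`ere}, Ann. Sci. \'Ecole Norm. Sup. 12 (1979).
\bibitem{HM} H. Hauser and G. M\"uller, \emph{Algebraic singularities have maximal reductive automorphism groups}, Nagoya Math. J. 113 (1989), 181--186.
\bibitem{He} R. A. Hepworth, \emph{The topology of certain 3-Sasakian 7-manifolds}, arXiv:math/0511735.
\bibitem{MSY} D. Martelli, J. Sparks, and S.-T. Yau, \emph{Sasaki--Einstein manifolds and volume minimisation}, Comm. Math. Phys. 280 (2008).
\bibitem{NO} Y. Namikawa and Y. Odaka, \emph{Canonical torus action on symplectic singularities}, arXiv:2503.15791.
\bibitem{No} M. V. Nori, \emph{Zariski's conjecture and related problems}, Ann. Sci. \'Ecole Norm. Sup. 16 (1983).
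\bibitem{Od} Y. Odaka, \emph{Symplectic singularity as hyperK\"ahler cone}, arXiv:2610.35510.
\bibitem{PP} H. Pedersen and Y. S. Poon, \emph{A note on rigidity of 3-Sasakian manifolds}, Proc. Amer. Math. Soc. 127 (1999).
\bibitem{Sm} S. Smale, \emph{On the structure of manifolds}, Amer. J. Math. 84 (1962).
\bibitem{Te} C. Teleman, \emph{The r\^ole of Coulomb branches in 2D gauge theory}, J. Eur. Math. Soc. 23 (2021).
\bibitem{We1} B. Webster, \emph{Koszul duality between Higgs and Coulomb categories $\mathcal O$}, arXiv:1611.06541.
\bibitem{We2} B. Webster, \emph{On the geometry of Coulomb branches}, arXiv:2607.15177.
\bibitem{XZ} C. Xu and Z. Zhuang, \emph{Stable degeneration, non-degenerate forms, and Kaledin's conjecture}, with an appendix by H. Guenancia, arXiv:2606.02401.
\bibitem{Ze} E. C. Zeeman, \emph{Twisting spun knots}, Trans. Amer. Math. Soc. 115 (1965).
\end{thebibliography}

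\end{document}
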